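\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{tm}{Theorem}[section]
\newtheorem{lem}[tm]{Lemma}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\ep{\varepsilon}
\def\p{\partial}
\def\be{{\mathbf e}_1}

\begin{document}

\title{Convergence to traveling waves in parabolic-parabolic chemotaxis systems with logistic source on $\R^N$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We determine the large time shape of invasions governed by the chemotaxis system
$$
\begin{cases}
u_t=\Delta u-\chi\nabla\cdot(u\nabla v)+u(a-bu),\quad x\in\R^N\\
\tau v_t=\Delta v-v+u,\quad x\in\R^N,
\end{cases}
$$
under the dimension-free condition
$$
\tau+\frac1a\ge\frac12,\qquad \frac{\chi^2}{b^2}\le\min\Big\{\frac12\Big(\tau^2+\frac1a\Big),\ 4\Big(\tau+\frac1a\Big)\Big\}.
$$
We prove that the traveling wave $(U,V)$ of speed $2\sqrt a$ is unique up to translation and attracts every bounded solution with compactly supported data and $u\not\equiv0$. More precisely, there is a continuous function $s_\infty$ on $S^{N-1}$ such that
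$$
u(x,t)-U\Big(|x|-2\sqrt a\,t+\frac{N+2}{2\sqrt a}\ln t-s_\infty\Big(\frac{x}{|x|}\Big)\Big)\to0\quad\text{as }t\to\infty,
$$
uniformly near and ahead of the front. If $\chi<4b/\sqrt a$, the convergence is uniform on $\R^N$. This extends the classical convergence theorem for the Fisher--KPP equation to a system with no comparison principle. The condition admits any $\chi>0$ when $\tau$ is large, so the wave is selected even when the state $(\frac ab,\frac ab)$ behind it is Turing unstable. We also prove uniqueness, and stability under large perturbations, of all faster waves. The main tool is a weighted spatial average of a relative entropy, which turns out to be a sub-solution of the heat equation.
\end{abstract}

\section{Introduction}

In the models of Keller and Segel \cite{KeSe}, a population moves up the gradient of a chemical that it produces. When the population also grows logistically, its density $u(x,t)$ and the concentration $v(x,t)$ of the chemical satisfy
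\begin{equation}\label{KS}
\begin{cases}
u_t=\Delta u-\chi\nabla\cdot(u\nabla v)+u(a-bu),\quad x\in\R^N\\
\tau v_t=\Delta v-v+u,\quad x\in\R^N,
\end{cases}
\end{equation}
where $a,b,\chi,\tau$ are positive constants. This paper describes how an initially localized population invades the space.

For $\chi=0$, the first equation is the Fisher--KPP equation \cite{Fis,KPP},
\begin{equation}\label{KPP}
u_t=\Delta u+u(a-bu).
\end{equation}
Its traveling waves have speeds $c\ge2\sqrt a$, and the slowest one governs the Cauchy problem. A solution with compactly supported data has its front at distance $m(t)+O(1)$ from the origin, where
\begin{equation}\label{m}
m(t)=2\sqrt a\,t-\frac{N+2}{2\sqrt a}\ln t,
\end{equation}
and in each direction it converges to a translate of the slowest wave. This is due to Bramson \cite{Bra} for $N=1$, after \cite{KPP}. For $N\ge2$ it is the outcome of works of G\"artner \cite{Gar}, Ducrot \cite{Duc}, and Roquejoffre, Rossi and Roussier-Michon \cite{RRR}. The proofs depend on the comparison principle or on probabilistic representations special to \eqref{KPP}.

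A {\it traveling wave solution} of \eqref{KS} with speed $c$ is a bounded positive solution of the form $(U,V)(x\cdot\xi-ct)$, where $\xi\in S^{N-1}$ and $(U,V)(\infty)=(0,0)$. It {\it connects} $(\frac ab,\frac ab)$ and $(0,0)$ if also $(U,V)(-\infty)=(\frac ab,\frac ab)$. The following results are the closest to ours.

\begin{itemize}
\item Salako and Shen \cite{SaSh1} constructed connecting waves for small $\chi$ and a bounded interval of speeds, and excluded speeds below $2\sqrt a$. In \cite{SaSh2} they obtained all speeds $c\ge2\sqrt a$ when $\chi<\frac b2$ and $\tau\ge\frac12(1-\frac1a)_+$, and raised the question of stability.
\item Shen and Xue \cite{ShXu} proved that the front is at $2\sqrt a\,t+o(t)$ when $\tau=1$ and $\chi<4b/N$.
\item For $\tau=0$, waves and spreading speeds are studied in \cite{HeRe,NPR,SSX}. Shen \cite{She} proved uniqueness and weighted stability of waves whose speed exceeds a threshold larger than the minimal speed. Ibrahim and Yue \cite{IbYu} proved nonlinear stability of the critical front for a Fisher--KPP equation with weak nonlocal advection.
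\item For equations without a comparison principle on the line, Avery and Scheel \cite{AvSc} derived front selection for open classes of steep data from spectral hypotheses. Gar\'enaux \cite{Gare} proved local stability of a critical front with a Turing unstable wake in a model system.
\end{itemize}

These results leave open whether the waves of \eqref{KS} are the shapes that localized populations actually develop. We are not aware of such a theorem for any $\chi>0$, even when $N=1$. We prove it in all dimensions under the hypothesis

\medskip
\noindent{\bf (H)}\qquad $\displaystyle \tau+\frac1a\ge\frac12\quad\text{and}\quad\frac{\chi^2}{b^2}\le\min\Big\{\frac12\Big(\tau^2+\frac1a\Big),\ 4\Big(\tau+\frac1a\Big)\Big\}.$
\medskip

Initial functions $u_0,v_0$ are always nonnegative, with $u_0,v_0,\nabla v_0$ bounded and uniformly continuous. The corresponding classical solution is called {\it bounded} if it exists for all $t>0$ and $\sup u<\infty$. By \cite[Theorem 1.3 and Remark 1.3]{HSZ}, every solution is bounded if $N\le2$, or if $N\ge3$ and $\chi/b$ is less than a constant depending only on $N$.

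We begin with two theorems on the waves themselves.

\medskip
\noindent{\bf Theorem A.} {\it Assume {\rm (H)}. For every $c\ge2\sqrt a$, \eqref{KS} has a traveling wave solution with speed $c$, and its profile $(U_c,V_c)$ is unique up to translation. It connects $(\frac ab,\frac ab)$ and $(0,0)$.}

\medskip
\noindent{\bf Theorem B.} {\it Assume {\rm (H)}. Let $c>2\sqrt a$, $\mu=\frac12(c-\sqrt{c^2-4a})$ and $\xi\in S^{N-1}$. Let $(u,v)$ be a bounded solution such that, for some $\delta>0$,
$$
u_0(x)=U_c(x\cdot\xi)\big(1+O(e^{-\delta x\cdot\xi})\big),\quad v_0(x)=O\big(e^{-(\frac\mu2+\delta)x\cdot\xi}\big)\quad\text{as }x\cdot\xi\to\infty.
$$
Then there is $c'<c$ such that
$$
\lim_{t\to\infty}\ \sup_{x\cdot\xi\ge c't}\big|(u,v)(x,t)-(U_c,V_c)(x\cdot\xi-ct)\big|=0.
$$}

We then turn to localized data. Theorem C locates the front under a condition weaker than (H), and Theorem D is our main result.

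\medskip
\noindent{\bf Theorem C.} {\it Assume that
\begin{equation}\label{H0}
\frac{\chi^2}{b^2}-\frac{4\chi}{b}<16\Big(\tau+\frac1a-\frac12\Big).
\end{equation}
Let $(u,v)$ be a bounded solution with $u_0,v_0$ compactly supported and $u_0\not\equiv0$. Then there is $C>0$ such that
$$
u(x,t)\le C\big(1+(|x|-m(t))_+\big)e^{-\sqrt a(|x|-m(t))}\quad\forall\,x\in\R^N,\ t\ge1,
$$
and
$$
\liminf_{t\to\infty}\ \min_{|x|\le m(t)}u(x,t)>0.
$$}

\noindent{\bf Theorem D.} {\it Assume {\rm (H)}. Let $(u,v)$ be a bounded solution with $u_0,v_0$ compactly supported and $u_0\not\equiv0$. Then there is a continuous function $s_\infty:S^{N-1}\to\R$ such that, for every $L>0$,
\begin{equation}\label{main}
\lim_{t\to\infty}\ \sup_{|x|\ge m(t)-L}\Big|(u,v)(x,t)-(U_{2\sqrt a},V_{2\sqrt a})\Big(|x|-m(t)-s_\infty\Big(\frac x{|x|}\Big)\Big)\Big|=0.
\end{equation}
If in addition $\chi<4b/\sqrt a$, then \eqref{main} holds with the supremum taken over all $x\ne0$.}

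\medskip
\noindent{\bf Remark 1.}
\begin{description}
\item[(i)] (H) holds for $a=b=\tau=\chi=1$. It holds for all $\chi\le\frac b2$ if $a\le2$ or $\tau\ge1/\sqrt2$. Given any $a,b,\chi$, it holds for all large $\tau$. When $\tau=1$, \eqref{H0} holds for all $\chi\le5b$, which contains the range of \cite{ShXu} in every dimension.

\item[(ii)] The state $(\frac ab,\frac ab)$ is linearly unstable exactly when $\chi>b(1+a^{-1/2})^2$. If $a=1$ and $\tau\ge6$, Theorem D therefore gives uniform convergence on $\R^N$ for all $\chi$ below this Turing threshold, which is $4b$. It gives convergence at the front beyond the threshold as well. In the unstable case, Theorem B shows that the unstable state is attained on a region of linearly growing width behind a fast front.

\item[(iii)] We do not claim that (H) or \eqref{H0} is optimal, and we do not determine the spreading speed when \eqref{H0} fails. For $N\ge3$, boundedness is an assumption outside the range quoted above.
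\end{description}

Let us describe the proofs. We compare a solution with a wave through the relative entropy $E=u-U-U\ln(u/U)$. For constant $U$, adding a multiple of $(v-V)^2$ to $E$ gives a known Lyapunov functional on bounded domains \cite{BaWi,HeZh}. Guo and Shimojo \cite{GuSh} used exponentially weighted relative entropies for waves of reaction-dispersal systems with equal diffusivities; see also \cite{CKKV} for entropy methods in a different chemotaxis model. In \eqref{KS}, the cross-diffusion leaves terms with no pointwise sign. Our key observation is that convolution with a slowly varying kernel restores a sign: the convolved weighted entropy is a sub-solution of the heat equation (Theorem \ref{sub}). It follows that a bounded ancient solution which is asymptotic to a wave in its leading edge is that wave (Theorem \ref{liouville}).

This Liouville theorem is used twice. Applied to the zero solution, it shows that $u$ never touches the inner edge of a barrier placed ahead of the front. Applied to the minimal wave, it turns linear asymptotics in the leading edge into \eqref{main}. The idea that the logarithmic delay and the shift are determined by a linear Dirichlet problem comes from \cite{HNRR,NRR}. It was used without a comparison principle in \cite{BHR} to locate the front of the nonlocal Fisher--KPP equation.

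The paper has three further sections. Section 2 constructs the waves, with the bounds that the entropy method needs. Section 3 contains the sub-solution, the Liouville theorems, and the proofs of Theorems A and B. Section 4 treats compactly supported data and proves Theorems C and D.

\section{Traveling wave solutions}

In this section we fix the normalization, recall some standard estimates, and construct the waves.

Replace $(u,v)(x,t)$ by $(\frac bau,\chi v)(x/\sqrt a,t/a)$, and put $\lambda=1/a$ and $\beta=\chi/b$. In the frame moving with speed $c$ in the direction $\be=(1,0,\dots,0)$, the system becomes
\begin{equation}\label{frame}
\begin{cases}
u_t=\Delta u+c\,\p_1u-\nabla\cdot(u\nabla v)+u(1-u)\\
\tau v_t=\Delta v+\tau c\,\p_1v-\lambda v+\beta u.
\end{cases}
\end{equation}
The fixed frame is $c=0$. We work with \eqref{frame} from now on. The minimal speed is $2$, the positive equilibrium is $(1,\beta/\lambda)$, and (H) reads
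$$
\lambda+\tau\ge\tfrac12,\qquad\beta^2\le\tfrac12(\tau^2+\lambda),\qquad\beta^2\le4(\tau+\lambda).
$$
An {\it ancient solution} is a nonnegative solution of \eqref{frame} on $\R^N\times(-\infty,0]$ with $u$ and $v$ bounded. We write $\Gamma(x,t)=(4\pi t)^{-N/2}e^{-|x|^2/4t}$ and $x=(x_1,x')$. We use the following standard facts.

\begin{description}
\item[(P1)] For a bounded solution, $v$ and $\nabla v$ are bounded by Duhamel's formula. By parabolic regularity, all derivatives of $u$ and $v$ are then bounded for $t\ge\frac12$. Hence every sequence of translates has a subsequence converging locally with all derivatives. Ancient solutions also have bounded derivatives.
\item[(P2)] The first equation is a linear equation for $u$ in divergence form with bounded coefficients. On bounded time intervals, its fundamental solution has Gaussian upper and lower bounds \cite{Aro}.
\item[(P3)] On unit balls, $\|f\|_{C^2}\le C_n\|f\|_{C^0}^{1-2/n}\|f\|_{C^n}^{2/n}$ for every $n\ge3$.
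\end{description}

The profile of a wave solves
\begin{equation}\label{profile}
U''+cU'-(UV')'+U(1-U)=0,\qquad V''+\tau cV'-\lambda V+\beta U=0.
\end{equation}
With $P=V'$ and $Q=U'+(c-P)U$, the first equation reads
\begin{equation}\label{UQ}
U'=Q-(c-P)U,\qquad Q'=U(U-1).
\end{equation}
For bounded $U$, the second equation has a unique bounded solution $V$, and its derivative is
\begin{equation}\label{P}
\mathcal P[U](r)=g\int_0^\infty\Big(\nu_-e^{-\nu_-s}U(r+s)-\nu_+e^{-\nu_+s}U(r-s)\Big)ds,
\end{equation}
where $g=\beta/\sqrt{\tau^2c^2+4\lambda}$ and $\nu_\pm=\frac12(\sqrt{\tau^2c^2+4\lambda}\pm\tau c)$.

\begin{tm}\label{exist}
Suppose that $\beta^2\le\frac12(\tau^2+\lambda)$ and $c\ge2$. Then \eqref{profile} has a positive solution with $(U,V)(-\infty)=(1,\beta/\lambda)$, $(U,V)(\infty)=(0,0)$, and
\begin{equation}\label{wavebounds}
U\le\tfrac32,\qquad V'\le\tfrac12U.
\end{equation}
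\end{tm}

\begin{proof}
We have $g\le\frac1{2\sqrt2}<\frac4{11}$. Consider the property
\begin{equation}\label{almost}
0<U\le\tfrac32,\qquad U(s)\le\tfrac94U(r)\quad\text{whenever }r\le s.
\end{equation}
Suppose that it holds on $\R$, and let $i=\inf_{(-\infty,r]}U$ and $j=\sup_{[r,\infty)}U$. Then $j\le\min\{\frac32,\frac94i\}$, so $j-i\le\min\{\frac56,\frac54U(r)\}$. By \eqref{P}, $-\frac32g\le\mathcal P[U](r)\le g(j-i)$. Hence
\begin{equation}\label{Pbounds}
-\tfrac6{11}\le\mathcal P[U]\le\min\{\tfrac{10}{33},\tfrac5{11}U\}.
\end{equation}

\noindent{\bf Step 1.} {\it A problem on $[-n,0]$, $n>5$.} Extend $U\in C([-n,0])$ continuously by constants, and let $P_U=\max\{-\frac6{11},\min\{\frac{10}{33},\mathcal P[U]\}\}$. For $0\le\vartheta\le1$, consider
\begin{equation}\label{bvp}
U'=Q-(c-\vartheta P_U)U,\quad Q'=\vartheta U_+(U-1),\quad Q(-n)=cU(-n),\quad U(0)=\tfrac1n.
\end{equation}
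This is the equation $U=\frac1n+\vartheta\mathcal T(U)$, where $y=\mathcal T(U)$ is the unique solution of
$$
y'+c\big(y-y(-n)\big)=P_UU+\int_{-n}^rU_+(U-1),\qquad y(0)=0.
$$
The map $\mathcal T$ is continuous and compact on $C([-n,0])$. We claim that every solution of \eqref{bvp} satisfies \eqref{almost}.

Suppose that $U$ has a zero, and let $r_2$ be the largest one. Then $Q(r_2)=U'(r_2)\ge0$. Equality would force $U\equiv0$ by uniqueness for ODEs. So $U<0$ on a maximal interval $(r_1,r_2)$, on which $Q$ is a positive constant. But either $r_1=-n$ and $Q(r_1)=cU(r_1)\le0$, or $Q(r_1)=U'(r_1)\le0$. This contradiction shows that $U>0$.

Put $c_-=c-\frac{10}{33}$ and $c_+=c+\frac6{11}$. Since $c\ge2$, we have $c_+/c_-\le\frac32$. Moreover, $Q\ge c_-U$ wherever $U'\ge0$, and $Q\le c_+U$ wherever $U'\le0$. Both inequalities hold at $-n$.

If $\max U=U(r_0)>1$, let $r_1$ be the first point after $r_0$ at which $U=1$. Since $Q$ is nondecreasing on $[r_0,r_1]$,
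$$
c_-U(r_0)\le Q(r_0)\le Q(r_1)\le c_+.
$$
Thus $U\le\frac32$.

Next let $r<s$. The last inequality in \eqref{almost} is clear unless $U(r)<\min\{1,U(s)\}$. In that case, let $r_0$ be a minimum point of $U$ on $[-n,s]$, and let $r_1$ be the first point after $r_0$ at which $U=\min\{1,U(s)\}$. Since $Q$ is nonincreasing on $[r_0,r_1]$,
$$
c_-\min\{1,U(s)\}\le Q(r_1)\le Q(r_0)\le c_+U(r).
$$
Therefore $U(s)\le\frac32\min\{1,U(s)\}\le\frac94U(r)$, and the claim is proved.

By the Leray--Schauder theorem, \eqref{bvp} has a solution for $\vartheta=1$. By \eqref{Pbounds}, it satisfies $P:=P_U=\mathcal P[U]$.

\smallskip
\noindent{\bf Step 2.} {\it The limit $n\to\infty$.} The function $q=Q/U$ satisfies
$$
q'=-q^2+(c-P)q+U-1,\qquad q(-n)=c.
$$
By \eqref{Pbounds}, the right side is positive at $q=1$ and negative at $q=c+1$. Hence $1\le q\le c+1$, and $U'/U=q-c+P$ is bounded independently of $n$.

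Let $r_n$ be the smallest point of $[-n,0]$ at which $U\le\frac15$. On $[r_n,0]$ we have $U\le\frac12$ by \eqref{almost}, so $Q'\le-Q/(2c+2)$. Thus
$$
U(r)\le Q(r)\le(c+1)e^{-(r-r_n)/(2c+2)},\qquad r_n\le r\le0.
$$
Taking $r=0$ gives $|r_n|\le C\ln n$. So $r_n+n\to\infty$, and $U(r_n)=\frac15$ for large $n$. Also $r_n\to-\infty$, because $U'/U$ is bounded. Translate $r_n$ to the origin and pass to the limit along a subsequence, using dominated convergence in \eqref{P}. We obtain a solution of \eqref{profile} on $\R$ which satisfies \eqref{almost}, \eqref{Pbounds} and $1\le q\le c+1$. It tends to zero at $\infty$, and $U\ge\frac15$ on $(-\infty,0]$.

\smallskip
\noindent{\bf Step 3.} {\it The limit at $-\infty$.} Multiply the first equation of \eqref{profile} by $U'/U$, and use $\beta U'=\lambda P-P''-\tau cP'$. This gives
$$
\Big(\frac{(U-1)^2}2-\frac{U'^2}{2U}+\frac{\lambda P^2-P'^2}{2\beta}\Big)'=\frac{c-P+q}2\,\frac{U'^2}U+\frac{\tau c}\beta P'^2.
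$$
The expression in parentheses is bounded, so $U',P'\in L^2(\R)$. All derivatives are bounded, and therefore $U',U'',P'\to0$ at $-\infty$. Then $U(1-U)\to0$ by \eqref{profile}. Hence $U(-\infty)=1$ and $V(-\infty)=\beta/\lambda$.
\end{proof}

For $c\ge2$, let $\mu\in(0,1]$ be the smaller root of $\mu^2-c\mu+1=0$, and set
$$
\omega(r)=re^{-r}\ \text{ if }c=2,\qquad\omega(r)=e^{-\mu r}\ \text{ if }c>2.
$$

\begin{lem}\label{tail}
For every traveling wave with speed $c\ge2$, the limit $A=\lim_{r\to\infty}U(r)/\omega(r)\in[0,\infty)$ exists. It is approached exponentially fast if $c>2$. For the waves of Theorem \ref{exist}, $A>0$.
\end{lem}

\begin{proof}
The origin is a hyperbolic equilibrium of \eqref{profile}, so $U$ and $P$ decay exponentially at $\infty$. By \eqref{UQ}, the functions $Z=e^{\mu r}U$ and $Y=e^{\mu r}(Q-\mu U)$ satisfy
$$
Y'=(U-\mu P)Z,\qquad Z'=Y-(c-2\mu-P)Z.
$$
The second equation gives $Z(r)\le C(1+r)(1+\sup_{[0,r]}|Y|)$ for $r\ge0$. By the first equation and Gronwall's inequality, $Y$ is bounded and converges exponentially to a limit $Y_\infty$. Hence $Z/r\to Y_\infty$ if $c=2$, and $Z\to Y_\infty/(c-2\mu)$ exponentially if $c>2$. Under \eqref{wavebounds} we have $Y'>0$, and $Y(-\infty)=0$, so $Y_\infty>0$.
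\end{proof}

From now on, $(U_c,V_c)$ is a wave given by Theorem \ref{exist}, translated so that $A=1$.

\section{Sub-solutions and Liouville theorems}

In this section we construct the sub-solution that replaces the comparison principle. We then derive two Liouville theorems and prove Theorems A and B.

\subsection{The averaged relative entropy}

Let $(U,V)(x_1)$ be a stationary solution of \eqref{frame}, either positive or identically zero. Let $(u,v)$ be a nonnegative solution, with $u>0$ in the first case. Put
$$
w=u-U,\qquad\eta=v-V,\qquad E=u-U-U\ln\frac uU,
$$
where $E=u$ if $U\equiv0$. Since $E=\int_U^u(s-U)s^{-1}ds$, we have
\begin{equation}\label{Ew}
w^2\le2\max\{u,U\}E.
\end{equation}

\begin{lem}\label{pointwise}
We have
\begin{align}
E_t-\Delta E-c\,\p_1E+\nabla\cdot(E\nabla V+w\nabla\eta)&\le(1-U)E-w^2+\tfrac14U|\nabla\eta|^2,\label{Eineq}\\
\tfrac12\big(\tau\p_t-\Delta-\tau c\,\p_1\big)\eta^2&=\beta w\eta-|\nabla\eta|^2-\lambda\eta^2.\label{etaeq}
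\end{align}
\end{lem}

\begin{proof}
Identity \eqref{etaeq} is immediate, and so is \eqref{Eineq} when $U\equiv0$. Let $U>0$ and $l=\ln(u/U)$. As a function of $(u,U)$, $E$ satisfies
$$
uE_u=w,\qquad uE_u+UE_U=E,\qquad\Delta E=E_u\Delta u+E_U\Delta U+U|\nabla l|^2.
$$
Write the equation for $u$ as
$$
u_t-\Delta u-c\,\p_1u+\nabla\cdot(u\nabla V)=(1-U)u-uw-\nabla\cdot(u\nabla\eta).
$$
Multiply it by $E_u$, multiply the equation for $U$ by $E_U$, and add:
$$
E_t-\Delta E-c\,\p_1E+\nabla\cdot(E\nabla V)=(1-U)E-w^2-U|\nabla l|^2-E_u\nabla\cdot(u\nabla\eta).
$$
Finally, $E_u\nabla\cdot(u\nabla\eta)=\nabla\cdot(w\nabla\eta)-U\nabla l\cdot\nabla\eta$, and $\nabla l\cdot\nabla\eta-|\nabla l|^2\le\frac14|\nabla\eta|^2$.
\end{proof}

For $K\ge0$ and $0\le\theta\le1$, consider the condition
\begin{equation}\label{S}
(K+\theta^2)\beta^2<4\theta^2\beta+16\sigma_\theta,\qquad\text{where }\ \sigma_\theta=\lambda+\frac\tau2(1+\theta^2)-\frac{\theta^2}2.
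\end{equation}
For $K=0$ and $\theta=1$, this is \eqref{H0}.

Hypothesis (H) implies \eqref{S} for all $K\le\frac32$ and $0\le\theta\le1$. Indeed, \eqref{S} is affine in $\theta^2$, so only the endpoints need checking. At $\theta=0$, we have $\frac32\beta^2\le6(\lambda+\tau)<16\sigma_0$. At $\theta=1$, we need $\frac52\beta^2-4\beta<16(\lambda+\tau)-8$. If $\beta<\frac85$, the left side is negative and the right side is nonnegative. If $\beta\ge\frac85$, the right side is at least $4\beta^2-8$, which exceeds the left side.

For $0<\ep<1$, let $\rho(x)=\exp(-\ep\sqrt{1+|x|^2})$. Then $|\nabla\rho|\le\ep\rho$ and $|\Delta\rho|\le(N+1)\ep\rho$. For $\kappa>0$, define
\begin{equation}\label{M}
M(y,t)=\int_{\R^N}\rho(x-y)\,e^{\theta x_1}\Big(E+\frac{\kappa\tau}2\eta^2\Big)(x,t)\,dx.
\end{equation}

\begin{tm}\label{sub}
Let $c\ge2$. Let either $(U,V)=(0,0)$ and $K=0$, or $(U,V)=(U_c,V_c)$ and $K=\frac32$. Suppose that $0<\theta\le1$ and that \eqref{S} holds. Then there are $\kappa,\ep>0$ with the following property. On any time interval on which $u$ is bounded and
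\begin{equation}\label{growth}
e^{\theta x_1}\big(E+\eta^2+|\nabla\eta|^2\big)\le C(1+|x_1|),
\end{equation}
the continuous function $M$ satisfies, in the sense of distributions,
\begin{equation}\label{subeq}
\mathcal LM:=M_t-\Delta M-(c-2\theta)\p_1M+\gamma M\le0,\qquad\gamma=c\theta-\theta^2-1.
\end{equation}
\end{tm}

\begin{proof}
By \eqref{S}, we can fix $\kappa$ such that
\begin{equation}\label{kappa}
\frac{K+\theta^2}4<\kappa<\frac{4\sigma_\theta+\theta^2\beta}{\beta^2}.
\end{equation}
Let $\ep<\theta$ and $\phi(x)=e^{\theta x_1}\rho(x-y)$. Write $M=M_1+M_2$, where $M_1=\int\phi E$. We test \eqref{Eineq} and \eqref{etaeq} with $\phi$, moving all spatial derivatives on their left sides onto $\phi$. This is justified by a cut-off, \eqref{Ew} and \eqref{growth}. The constants $C$ below depend only on $N,c,\theta,\kappa$ and the coefficients of the system.

We have
$$
\Delta\phi-c\,\p_1\phi+\phi=e^{\theta x_1}\big(\Delta_y+(c-2\theta)\p_{y_1}-\gamma\big)\rho(x-y).
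$$
Also $0\le\p_1\phi\le2\phi$, so $V'\p_1\phi\le U\phi$ by \eqref{wavebounds}. Thus \eqref{Eineq} gives
$$
\mathcal LM_1\le\int\phi\Big(\theta w\,\p_1\eta-w^2+\frac K4|\nabla\eta|^2+\ep|w||\nabla\eta|\Big).
$$
Next, $|\nabla M_2|+|\Delta M_2|\le C\ep M_2$ and $\lambda+\frac\tau2(c\theta-\gamma)-\frac{\theta^2}2=\sigma_\theta$. Thus \eqref{etaeq} gives
$$
\mathcal LM_2\le\kappa\int\phi\big(\beta w\eta-|\nabla\eta|^2-\sigma_\theta\eta^2\big)+C\ep\int\phi\eta^2.
$$
An integration by parts also gives
$$
0\le-\frac{\kappa\beta\theta}2\int\phi\Big(\eta\,\p_1\eta+\frac\theta2\eta^2\Big)+C\ep\int\phi\eta^2.
$$
Adding these three inequalities, we get
$$
\mathcal LM\le\int\phi\Big(-\mathcal Q+C\ep\big(w^2+\eta^2+|\nabla\eta|^2\big)\Big),
$$
where
$$
\mathcal Q=\Big(w-\frac{\theta\,\p_1\eta+\kappa\beta\eta}2\Big)^2+\Big(\kappa-\frac K4\Big)|\nabla\eta|^2-\frac{\theta^2}4(\p_1\eta)^2+\frac\kappa4\big(4\sigma_\theta+\theta^2\beta-\kappa\beta^2\big)\eta^2.
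$$
By \eqref{kappa}, $\mathcal Q$ is a positive definite quadratic form in $(w,\eta,\nabla\eta)$. Hence \eqref{subeq} holds for small $\ep$.
\end{proof}

\subsection{Liouville theorems}

\begin{tm}\label{liouville}
Let $c\ge2$, and let $(u,v)$ be an ancient solution of \eqref{frame} such that
$$
\lim_{x_1\to\infty}\frac{u(x,t)}{\omega(x_1)}=A\in[0,\infty)\quad\text{uniformly in }(x',t).
$$
\begin{itemize}
\item[(1)] If $A=0$, and \eqref{S} holds with $K=0$ and $\theta=\mu$, then $(u,v)\equiv(0,0)$.
\item[(2)] If $A>0$ and {\rm (H)} holds, then $(u,v)(x,t)\equiv(U_c,V_c)(x_1-\mu^{-1}\ln A)$.
\end{itemize}
\end{tm}

\begin{proof}
In case (1), take $(U,V)=(0,0)$. In case (2), translate so that $A=1$, and take $(U,V)=(U_c,V_c)$. We apply Theorem \ref{sub} with $\theta=\mu$, so that $\gamma=0$.

We first estimate $\eta$. By \eqref{S}, $16\sigma_\mu>\mu^2(\beta^2-4\beta)\ge-4\mu^2$. At $\nu=\mu/2$, the quantity $\lambda+\tau c\nu-\nu^2$ equals $\sigma_\mu+\mu^2/4$, which is positive. So it is positive for all $\nu\in(\mu/2,\mu)$ close to $\mu/2$. Fix such a $\nu$. Since $\eta$ is bounded,
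\begin{equation}\label{rep}
\eta(x,t)=\beta\int_0^\infty\!\!\int_{\R^N}e^{-\lambda s}\Gamma(y,s)\,w(x-y+\tau cs\,\be,t-\tau s)\,dy\,ds.
\end{equation}
As $|w|\le C\min\{1,e^{-\nu x_1}\}$, this gives $|\eta|+|\nabla\eta|\le C\min\{1,e^{-\nu x_1}\}$. Hence $e^{\mu x_1}(\eta^2+|\nabla\eta|^2)$ is bounded and tends to $0$ as $|x_1|\to\infty$.

We next estimate $E$. In both cases, $E=o(\omega(x_1))$ as $x_1\to\infty$. In case (1), $E$ is bounded. In case (2), for large $r_0$, $u$ has a positive lower bound on $\{x_1=r_0\}$. Harnack's inequality gives $u(x,t)\ge C^{-1}u(y,t-1)$ for $|x-y|\le1$. By iteration, $|\ln u|\le C(1+|x_1|)$ for $x_1\le r_0$, and so $E\le C(1+|x_1|)$ there.

Thus \eqref{growth} holds. Let $\overline M(r)=\sup\{M(y,t):y_1=r,\ t\le0\}$. This function is locally bounded, and by dominated convergence
$$
\overline M(-\infty)=0,\qquad\overline M(r)=o\big(e^{\mu r}\omega(r)\big)\quad\text{as }r\to\infty.
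$$
In a strip $-L_1<y_1<L_2$, bounded solutions of $\mathcal Lf=0$ with zero boundary values decay exponentially in time. Sending the initial time to $-\infty$, we see that $M$ lies below every stationary solution $f(y_1)$ that dominates it on the boundary of the strip.

If $c>2$, this gives $M\le\overline M(-L_1)+\overline M(L_2)$. If $c=2$, then $\mathcal L$ is the heat operator, and
$$
M(y,t)\le\overline M(-L_1)+\frac{y_1+L_1}{L_2+L_1}\,\overline M(L_2).
$$
Let $L_2\to\infty$ and then $L_1\to\infty$. In both cases $M\equiv0$, that is, $(u,v)\equiv(U,V)$.
\end{proof}

The next lemma is a localized form of the argument in \cite{BaWi,HeZh}.

\begin{lem}\label{constant}
Suppose that $\beta^2<16\lambda$. If $(u,v)$ is an ancient solution of \eqref{frame} with $c=0$ and $\inf u>0$, then $(u,v)\equiv(1,\beta/\lambda)$.
\end{lem}

\begin{proof}
Take $(U,V)=(1,\beta/\lambda)$, $\theta=0$ and $\frac14<\kappa<4\lambda/\beta^2$ in \eqref{M}. Since $\inf u>0$, we have $E\le Cw^2$. Lemma \ref{pointwise} then gives
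$$
M_t\le\int\rho(x-y)\Big(-w^2+\kappa\beta w\eta-\kappa\lambda\eta^2-\big(\kappa-\tfrac14\big)|\nabla\eta|^2+C\ep\big(w^2+\eta^2+|\nabla\eta|^2\big)\Big)dx.
$$
For small $\ep$, the quadratic form is negative definite. Hence $M_t\le-\delta M$ for some $\delta>0$. As $M$ is bounded for $t\le0$, it vanishes.
\end{proof}

\subsection{Proofs of Theorems A and B}

\begin{proof}[Proof of Theorem A]
Existence is Theorem \ref{exist}. Any traveling wave with speed $c$ is an ancient solution of \eqref{frame}, and Theorem \ref{liouville} applies to it by Lemma \ref{tail}. Part (1) excludes $A=0$, and part (2) shows that the wave is a translate of $(U_c,V_c)$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Take $\xi=\be$ and work in the frame \eqref{frame} with speed $c$. Decrease $\delta$ so that $\nu=\frac\mu2+\delta$ is as in the proof of Theorem \ref{liouville}, and so that $U_c=e^{-\mu x_1}(1+O(e^{-\delta x_1}))$. Formula \eqref{rep}, with $(U_c,V_c)$ in place of $(w,\eta)$, gives $V_c+|V_c'|\le Ce^{-\nu x_1}$.

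Fix $T>1$. On $(0,T]$, (P2) gives $u\le C_Te^{-\mu x_1}$. Duhamel's formula then gives $v+\sqrt t\,|\nabla v|\le C_Te^{-\nu x_1}$. So $u|\nabla v|+u^2\le C_Tt^{-1/2}e^{-(\mu+\nu)x_1}$, and Duhamel's formula for $u$ yields
$$
u=e^{-\mu x_1}\big(1+O(e^{-\delta x_1})\big)\quad\text{as }x_1\to\infty,\text{ uniformly for }t\le T.
$$
Hence $E=O(e^{-(\mu+2\delta)x_1})$ as $x_1\to\infty$. The Gaussian lower bound in (P2) gives $E\le C_T(1+x_1^2)$ for $1\le t\le T$.

Choose $\mu<\theta<\min\{1,\mu+2\delta\}$. Then $\gamma>0$, and the left side of \eqref{growth} is bounded on $\R^N\times[1,T]$. By Theorem \ref{sub} and the maximum principle, $M(y,t)\le e^{-\gamma(t-1)}\sup M(\cdot,1)$ for $1\le t\le T$. Since $T$ is arbitrary, \eqref{Ew} gives
$$
\int_{|x-y|\le1}(w^2+\eta^2)(x,t)\,dx\le Ce^{-\gamma t-\theta y_1}\quad\forall\,t\ge1.
$$
By (P1), $w$ and $\eta$ tend to $0$ uniformly in $x_1\ge-\gamma t/(2\theta)$. The theorem follows with $c'=c-\gamma/(2\theta)$.
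\end{proof}

\section{Solutions with compactly supported initial functions}

In this section we prove Theorems C and D. Throughout, \eqref{H0} holds, and $(u,v)$ is a bounded solution of \eqref{frame} with $c=0$, with $u_0,v_0$ compactly supported and $u_0\not\equiv0$. Then $u>0$ for $t>0$. By (P1)--(P3) and Duhamel's formula, $u$, $v$ and their spatial derivatives up to order two have Gaussian tails, locally uniformly in $t\ge1$. Set
$$
k=\frac{N+2}2,\qquad m(t)=2t-k\ln t,\qquad z=|x|-m(t),\qquad\nu=\frac14\min\Big\{\frac12,\sqrt{\frac\lambda2}\Big\}.
$$
Up to an additive constant, $m(t)$ is the rescaled form of \eqref{m}.

\subsection{The upper bound}

We first prove two lemmas.

\begin{lem}\label{small}
\begin{itemize}
\item[(1)] For all $D,R>0$ there is $\delta>0$ such that, if $t\ge1$ and $u(x,t)\le\delta$, then $u(y,t)\le D$ for $|y-x|\le R$.
\item[(2)] There are $\delta_1,t_1>0$ such that, if $t\ge t_1$ and $u(x,t)\le\delta_1$, then $(u+\Delta v)(x,t)\le\frac12$.
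\end{itemize}
\end{lem}

\begin{proof}
Suppose that $u(x_n,t_n)\to0$ with $t_n\ge1$. By (P1) and the strong maximum principle, every limit of $u(x_n+\cdot,t_n+\cdot)$ vanishes for $t\le0$. This proves (1). If also $t_n\to\infty$, the limit is an ancient solution. Its second component then vanishes by \eqref{rep}, which proves (2).
\end{proof}

\begin{lem}\label{vdecay}
Let $X\in C^1([1,T])$ be nondecreasing, and put $r=|x|-X(t)$. Suppose that $u\le De^{-4\nu r}$ on $\R^N\times[1,T]$, and that $v\le De^{-4\nu r}$ at $t=1$. Then
$$
v\le CDe^{-4\nu r},\qquad|\nabla v|+|\Delta v|\le C\sqrt D\,e^{-2\nu r}\quad\text{on }\R^N\times[1,T],
$$
where $C$ does not depend on $D$, $X$ or $T$.
\end{lem}

\begin{proof}
We have $(4\nu)^2\le\lambda/2$ and $X'\ge0$. So for each $\xi\in S^{N-1}$, the function $\max\{1,2\beta/\lambda\}De^{-4\nu(x\cdot\xi-X(t))}$ is a super-solution of the linear equation for $v$. This gives the first bound. The second follows from (P1) and (P3) with $n=4$.
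\end{proof}

\begin{tm}\label{upper}
There is $C>0$ such that, for $t\ge1$,
\begin{equation}\label{ub}
u\le C(1+z_+)e^{-z},\qquad v+|\nabla v|+|\Delta v|\le Ce^{-2\nu z}.
\end{equation}
\end{tm}

\begin{proof}
Let $\ell\ge4/\nu$ and $t_0\ge\ell$ be large parameters. Put
$$
s=t+t_0,\qquad r=|x|-m(s),\qquad\zeta=r+\ell,\qquad B=s+s^{3/4},
$$
and, for $r\ge0$,
$$
h(r,s)=\frac\zeta\ell\exp\Big(-\frac{\zeta^2}{4B}-8s^{-1/4}\Big),\qquad\overline u=\delta\,(2-e^{-\nu r})\,e^{-r}h.
$$
The number $\delta>0$ will be chosen independently of $\ell$ and $t_0$.

\smallskip
\noindent{\bf Step 1.} {\it $\overline u$ is a super-solution as long as $v$ is small ahead of $r=0$.} For any function $f(r,s)$,
\begin{equation}\label{radial}
e^r(\p_t-\Delta-1)(e^{-r}f)=f_s-f_{rr}+d\,(f_r-f),\qquad d=\frac ks-\frac{N-1}{|x|}.
\end{equation}
Here $d=\frac3{2s}+\frac{(N-1)(r-k\ln s)}{2s|x|}$. So for $r\ge0$ and large $t_0$,
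$$
0\le d\le\min\Big\{\frac ks,\ \frac3{2s}+\frac{N\zeta}{s^2}\Big\}.
$$
A computation gives
$$
\frac{h_r}h=\frac1\zeta-\frac\zeta{2B},\qquad\frac{h_s-h_{rr}}h=\frac3{2B}+2s^{-5/4}+\frac{3\zeta^2s^{-1/4}}{16B^2}.
$$
Since $\frac3{2B}\ge\frac3{2s}-\frac32s^{-5/4}$, it follows that
$$
\frac{h_s-h_{rr}+d(h_r-h)}h\ge\frac12s^{-5/4}+\frac3{64}\zeta^2s^{-9/4}-(N+k)\zeta s^{-2}\ge\frac12s^{-5/4}-Cs^{-7/4}\ge0
$$
for large $t_0$. Now apply \eqref{radial} to $f=(2-e^{-\nu r})h$. Using $d\ge0$ and $h_r/h\le1/\ell\le\nu/4$, we obtain
$$
(\p_t-\Delta-1)\overline u\ge\frac{\nu^2}4e^{-\nu r}\,\overline u.
$$
Moreover, $|\nabla\overline u|\le C(1+r)\overline u$. Hence there is $D>0$, independent of $\ell$, $t_0$ and $\delta$, such that the conclusion of Lemma \ref{vdecay} with $X(t)=m(t+t_0)$ implies
\begin{equation}\label{super}
\mathcal A\overline u:=\overline u_t-\Delta\overline u+\nabla\cdot(\overline u\nabla v)-\overline u\ge0\quad\text{for }r\ge0.
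\end{equation}
Note that $\mathcal Au=-u^2\le0$.

\smallskip
\noindent{\bf Step 2.} {\it The barrier can fail only at $r=0$.} Choose $R$ with $\sup u\le De^{4\nu R}$, and then choose $\delta\le D/4$ as in Lemma \ref{small}(1). We have
\begin{equation}\label{barrier}
\overline u\le2\delta\Big(1+\frac r\ell\Big)e^{-r}\le\frac D2e^{-4\nu r}\quad\text{for }r\ge0.
\end{equation}
Given $\ell$, take $t_0$ so large that $\delta/2\le\overline u\le\delta$ on $r=0$. By the Gaussian tails, we may also require that, at $t=1$, $u<\overline u$ for $r\ge0$ and $v\le De^{-4\nu r}$ everywhere.

Let $T>1$ be the supremum of the times $T'$ such that, for $1\le t\le T'$,
\begin{equation}\label{boot}
u<\overline u\ \text{ on }r=0,\qquad u\le De^{-4\nu r}\ \text{ for }r\ge0.
\end{equation}
By the choice of $R$ and $\delta$, we have $u\le De^{-4\nu r}$ on all of $\R^N$ up to time $T$. So Lemma \ref{vdecay} applies and \eqref{super} holds. The maximum principle for the linear operator $\mathcal A$ gives $u\le\overline u$ for $r\ge0$, up to time $T$.

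If $T=\infty$, then \eqref{ub} follows, since $m(t+t_0)-m(t)$ is bounded. If $T<\infty$, the second condition in \eqref{boot} persists beyond $T$, by \eqref{barrier} and the Gaussian tails. So the first condition fails at $T$, and $u(x_*,T)\ge\delta/2$ at some point with $|x_*|=m(T+t_0)$.

\smallskip
\noindent{\bf Step 3.} {\it Conclusion.} Suppose that $T<\infty$ for all admissible $\ell$ and $t_0$. Let $\ell_n\to\infty$, with corresponding $t_{0,n}$, $T_n$ and points $x_n$. Then $|x_n|\to\infty$, and hence $T_n\to\infty$ by the Gaussian tails. For each $n$, make an orthogonal change of coordinates so that $x_n=|x_n|\be$. Along a subsequence,
$$
(u,v)(x+x_n+2t\,\be,\ t+T_n)
$$
converges to an ancient solution $(u_\infty,v_\infty)$ of \eqref{frame} with $c=2$. At these arguments, $r\to x_1$. So \eqref{barrier} gives $u_\infty\le2\delta e^{-x_1}$ for $x_1>0$, while $u_\infty(0,0)\ge\delta/2$. This contradicts Theorem \ref{liouville}(1).
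\end{proof}

\subsection{The leading edge}

\begin{tm}\label{edge}
The limit
$$
\alpha(\xi)=(4\pi)^{-N/2}\lim_{t\to\infty}\int_{\R^N}(x\cdot\xi-2t)\,e^{x\cdot\xi-2t}u(x,t)\,dx
$$
exists and is a positive continuous function on $S^{N-1}$. There is $C>0$ such that, for every $r\ge0$,
\begin{equation}\label{edgeeq}
\limsup_{t\to\infty}\ \sup_{\xi\in S^{N-1}}\big|e^ru\big((m(t)+r)\xi,t\big)-\alpha(\xi)r\big|\le C.
\end{equation}
\end{tm}

\begin{proof}
Choose coordinates in which $\xi=\be$. All estimates below are uniform in $\xi$. Let $f=-\nabla\cdot(u\nabla v)-u^2$ and
$$
W(x,t)=e^{x_1}u(x+2t\,\be,t),\qquad G(x,t)=e^{x_1}f(x+2t\,\be,t).
$$
Then $W_t=\Delta W+G$.

\smallskip
\noindent{\bf Step 1.} {\it The source term.} By \eqref{ub}, (P1) and (P3), $u+|\nabla u|\le Ce^{-(1-\nu)z_+}$. Together with \eqref{ub}, this gives $|f|\le Ce^{-z-\nu|z|}$.

Evaluate $z$ at the point $x+2t\,\be$, and let $p=|x+2t\,\be|-x_1-2t\ge0$. Then
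$$
x_1+k\ln t=z-p,\qquad|x'|^2\le2p\,|x+2t\,\be|\le2pt\,(2+|z|).
$$
So $|G|\le Ct^{-k}e^{-p-\nu|z|}$ and $|x_1+k\ln t|+|x'|/\sqrt t\le1+2(p+|z|)$. Therefore
\begin{equation}\label{G}
|G(x,t)|\le Ct^{-k}\exp\Big(-\frac\nu2\Big(|x_1+k\ln t|+\frac{|x'|}{\sqrt t}\Big)\Big),\qquad t\ge1.
\end{equation}
Let $I_0(t)=\int W\,dx$ and $I_1(t)=\int x_1W\,dx$. By \eqref{G},
$$
|I_1'(t)|=\Big|\int x_1G\,dx\Big|\le Ct^{-3/2}(1+\ln t).
$$
Thus $I_1(t)$ converges uniformly in $\xi$. Hence $\alpha$ exists and is continuous.

\smallskip
\noindent{\bf Step 2.} {\it Proof of \eqref{edgeeq}.} For $r\in\R$, let $x^r=(r-k\ln t)\be$, so that
$$
t^kW(x^r,t)=e^ru\big((m(t)+r)\be,t\big).
$$
Let $\Lambda$ be the signed measure $W(y,1)\,dy\otimes\delta_{s=1}+G(y,s)\,dy\,ds$ on $\R^N\times[1,t/2]$. By Duhamel's formula, $W(x^r,t)=W_1(r)+W_2(r)$, where
$$
W_1(r)=\int\Gamma(x^r-y,t-s)\,d\Lambda,\qquad W_2(r)=\int_{t/2}^t\!\int\Gamma(x^r-y,t-s)G(y,s)\,dy\,ds.
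$$

Put $\zeta=y_1+k\ln t$. For $t/2\le s\le t$, we have $|G(y,s)|\le Ct^{-k}e^{-\nu|\zeta|/2}$. The one-dimensional heat kernel $\Gamma_1$ satisfies $\Gamma_1(\cdot,s)\le s^{-1/2}$ and
$$
\int_0^\infty|\Gamma_1(r-\zeta,s)-\Gamma_1(r+\zeta,s)|\,ds=\min\{|r|,|\zeta|\}.
$$
Integrating first in $y'$, we obtain
\begin{equation}\label{late}
|W_2(0)|\le Ct^{-k+1/2},\qquad|W_2(r)-W_2(-r)|\le Ct^{-k},
\end{equation}
with $C$ independent of $r$.

Next, $\int d\Lambda=I_0(t/2)$ and $\int y_1\,d\Lambda=I_1(t/2)$. Put $\Theta=s+|y'|^2+\zeta^2$. By \eqref{G} and the Gaussian tail of $W(\cdot,1)$, for large $t$,
\begin{equation}\label{moments}
\int\Theta\,d|\Lambda|\le C\sqrt t,\qquad\int|\zeta|\Theta\,d|\Lambda|\le C\sqrt t\ln t.
\end{equation}
For $1\le s\le t/2$ and fixed $r$, the mean value theorem gives
\begin{align}
\Gamma(x^0-y,t-s)&=(4\pi t)^{-N/2}\big(1+O(\Theta/t)\big),\label{even}\\
\Gamma(x^r-y,t-s)-\Gamma(x^{-r}-y,t-s)&=(4\pi)^{-N/2}t^{-k}\,r\zeta\,\big(1+O(\Theta/t)\big).\label{odd}
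\end{align}
Since $u$ is bounded, $0\le W(x^0,t)\le Ct^{-k}$. Combining this with \eqref{late}, \eqref{moments} and \eqref{even}, we find that
\begin{equation}\label{mass}
I_0(t/2)=O(t^{-1/2}).
\end{equation}
Then, by \eqref{moments} and \eqref{odd},
$$
t^k\big(W_1(r)-W_1(-r)\big)=(4\pi)^{-N/2}r\big(I_1(t/2)+k\,I_0(t/2)\ln t\big)+O(t^{-1/2}\ln t)\ \to\ \alpha(\xi)r.
$$
For $r\ge0$ we have $0\le t^kW(x^{-r},t)\le\sup u$. Together with \eqref{late}, this proves \eqref{edgeeq}.

\smallskip
\noindent{\bf Step 3.} {\it Positivity of $\alpha$.} For $x_1\ge0$, let $\varphi(x_1)=x_1-\frac1{2\nu}(1-e^{-\nu x_1})$. Then $x_1/2\le\varphi\le x_1$, $\frac12\le\varphi'\le1$ and $\varphi''=\frac\nu2e^{-\nu x_1}$. Integrating by parts and dropping a nonnegative boundary term, we get
$$
\frac d{dt}\int_{x_1>0}\varphi W\,dx\ge\int_{x_1>0}\big(\varphi''+(\varphi+\varphi')\p_1v-\varphi u\big)W\,dx,
$$
where $u$ and $v$ are evaluated at $(x+2t\,\be,t)$. There $z\ge x_1+k\ln t$, so $u+|\nabla v|\le Ct^{-2\nu k}e^{-2\nu x_1}$ by \eqref{ub}. The integrand is therefore nonnegative for large $t$. Hence
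$$
\liminf_{t\to\infty}\int_{x_1>0}x_1W\,dx>0.
$$
On the other hand, $\int u\,dx\le Ct^N$ by \eqref{ub}. Splitting the integral at $x_1=-2k\ln t$ and using \eqref{mass}, we find
$$
\int_{x_1<0}|x_1|W\,dx\le2k\,I_0(t)\ln t+Ct^{N-2k}\ln t\ \to\ 0.
$$
Thus $\alpha(\xi)>0$.
\end{proof}

\subsection{Proofs of Theorems C and D}

\begin{proof}[Proof of Theorem C]
The upper bound is contained in Theorem \ref{upper}. For the lower bound, let $r_0$ be any sufficiently large number. By Theorem \ref{edge}, after increasing $t_1$ in Lemma \ref{small}(2), $u$ has a positive lower bound on $\{|x|=m(t)+r_0,\ t\ge t_1\}$.

Take $\delta>0$ smaller than this bound, than $\delta_1$, and than the minimum of $u(\cdot,t_1)$ on $\{|x|\le m(t_1)+r_0\}$. Suppose that $u$ takes the value $\delta$ in $\{|x|\le m(t)+r_0,\ t\ge t_1\}$. At the first such time, it does so at an interior minimum point, where $u_t\le0$. But at that point the equation gives $u_t\ge u(1-u-\Delta v)\ge\delta/2$. This contradiction shows that
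\begin{equation}\label{persist}
u(x,t)>\delta\quad\text{for }|x|\le m(t)+r_0,\ t\ge t_1.
\end{equation}
The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem D]
Recall that (H) implies \eqref{H0}. Let $s_\infty=\ln\alpha$, which is continuous by Theorem \ref{edge}.

Let $t_n\to\infty$ and $\xi_n\to\xi$ in $S^{N-1}$, and choose coordinates in which $\xi=\be$. Along a subsequence,
$$
(u,v)\big(x+m(t_n)\xi_n+2t\,\be,\ t+t_n\big)
$$
converges to an ancient solution $(u_\infty,v_\infty)$ of \eqref{frame} with $c=2$. For fixed $(x,t)$, the spatial argument has modulus $m(t+t_n)+x_1+o(1)$, and its direction tends to $\xi$. By \eqref{edgeeq}, (P1) and the continuity of $\alpha$,
$$
|e^{x_1}u_\infty(x,t)-\alpha(\xi)x_1|\le C\quad\text{for }x_1\ge0,\ t\le0.
$$
Theorem \ref{liouville}(2) gives $(u_\infty,v_\infty)=(U_2,V_2)(x_1-s_\infty(\xi))$. The sequences were arbitrary, so the convergence in \eqref{main} is uniform on $\{|z|\le L\}$ for every $L$. By \eqref{ub}, both terms in \eqref{main} are uniformly small when $z$ is large. This proves \eqref{main}.

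Finally, suppose that $\chi<4b/\sqrt a$, that is, $\beta^2<16\lambda$. Let $t_n\to\infty$ and $|x_n|-m(t_n)\to-\infty$. By \eqref{persist}, every limit of $(u,v)(x_n+\cdot,t_n+\cdot)$ is an ancient solution with $c=0$ whose first component is at least $\delta$. By Lemma \ref{constant},
$$
(u,v)(x_n,t_n)\to(1,\beta/\lambda)=(U_2,V_2)(-\infty).
$$
Together with \eqref{main}, this gives uniform convergence over all $x\ne0$.
\end{proof}

\end{document}
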